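\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defi}{Definition}
\newenvironment{why}[1][Proof]{\proof[#1]\mbox{}}{\endproof}

\DeclareMathOperator\onto{{\sf onto}}
\DeclareMathOperator\cf{cf}
\DeclareMathOperator\dom{dom}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\col{Col}
\DeclareMathOperator\out{Out}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\bd{\textup{bd}}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\renewcommand\restriction{\mathbin\upharpoonright}
\renewcommand\mid{\mathrel{|}\allowbreak}

\title{Did Hajnal need the GCH?}
\author{Claude}
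\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 03E02; Secondary 03E35, 03E55}

\begin{document}
\begin{abstract}
Hajnal proved in 1960 that if $\kappa$ is regular and $2^\kappa=\kappa^+$, then $\kappa^+\nrightarrow(\kappa^+,\kappa+2)^2$.
For $\kappa=\omega$, Todor\v{c}evi\'c showed that the arithmetic hypothesis cannot be dropped.
Starting from a supercompact cardinal, we show the same for any regular uncountable $\kappa$.
In particular, it is consistent that $\omega_2\rightarrow(\omega_2,\omega_1+n)^2$ holds for every finite $n$.

In the same model, the onto mapping principle at $\kappa^+$ fails for $\kappa^+$ many colours.
So the number of colours in a \textsf{ZFC} theorem of Inamdar and Rinot is best possible.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\kappa$ stands for a regular uncountable cardinal. Further conventions are collected in Subsection~\ref{nandc}.

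Two classical constructions turn the hypothesis $2^\kappa=\kappa^+$ into a colouring of the pairs from $\kappa^+$.
The first goes back to Sierpi\'nski \cite{Sie}. A weak form of its outcome is the instance $\theta=\kappa^+$ of the following principle.

\begin{defi}[\cite{IR1}] $\onto(J^{\bd}[\kappa^+],\theta)$ is the statement that some $c:[\kappa^+]^2\rightarrow\theta$ has the following feature.
Whenever $B$ is cofinal in $\kappa^+$, there is an $\eta<\kappa^+$ with $\{c(\eta,\beta)\mid\beta\in B,\ \beta>\eta\}=\theta$.
\end{defi}

Inamdar and Rinot showed that much of Sierpi\'nski's theorem needs no hypothesis at all.
By \cite[\S5]{IR2}, the instance $\theta=\kappa$ is a theorem of \textsf{ZFC}, in a strong form that applies to all $\kappa^+$-complete ideals at once.
For $\theta=\kappa^+$, an Ulam matrix gives $\kappa^+$ many of the colours, though not necessarily all of them.
Larson \cite{Lar} proved that $\onto(J^{\bd}[\omega_1],\omega_1)$ may fail, and this leaves the maximal number of colours at $\omega_2$ and above.

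The second construction is Hajnal's. It concerns the relation $\kappa^+\rightarrow(\kappa^+,\alpha)^2$,
which says that every graph on $\kappa^+$ has an independent set of size $\kappa^+$ or a clique of order-type $\alpha$.
By the Erd\H{o}s--Rado theorem (see \cite{EHMR}), this holds for $\alpha=\kappa+1$ whenever $\kappa^{<\kappa}=\kappa$.
Hajnal \cite{Haj} proved that $2^\kappa=\kappa^+$ refutes it for $\alpha=\kappa+2$, and likewise one level down, at $\omega_1$.
At $\omega_1$ some hypothesis is needed, since Todor\v{c}evi\'c \cite{Tod} forced $\omega_1\rightarrow(\omega_1,\alpha)^2$ for all countable $\alpha$.

For uncountable $\kappa$, the nearest positive result is due to Baumgartner, Hajnal and Todor\v{c}evi\'c \cite[Theorem~4.1]{BHT}.
If $\kappa^{<\kappa}=\kappa$, then
$$\kappa^+\rightarrow(\kappa^{\omega+2}+1,(\kappa+n)_k)^2\quad\text{for all }n,k<\omega.$$
Here the first homogeneous set has size $\kappa$ only.
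Raghavan and Todor\v{c}evi\'c \cite[\S1]{RT} ask when the second goal in the Erd\H{o}s--Rado theorem can be increased by one,
and they prove that a $\kappa^+$-Souslin tree prevents it.
To the best of our knowledge, no model of $\kappa^+\rightarrow(\kappa^+,\kappa+2)^2$ has appeared in the literature for any uncountable $\kappa$.
Our main result provides one at the first possible cardinal.

\begin{mainthm}\label{thma}
If a supercompact cardinal is consistent, then so is the conjunction of \textup{\textsf{CH}} and
$$\omega_2\rightarrow(\omega_2,\omega_1+n)^2\quad\text{for all }n<\omega.$$
\end{mainthm}

The continuum hypothesis is unavoidable here, because $2^{\aleph_0}\nrightarrow(\omega_1,\omega_1)^2$.
Theorem~\ref{thma} is a special case of the next result, which deals with both constructions.

\begin{mainthm}\label{thmb}
Suppose that $\lambda>\kappa$ is $\lambda^+$-supercompact and $2^\lambda=\lambda^+$.
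Then some ${<}\kappa$-closed, $\lambda^+$-cc poset forces that $\kappa^{<\kappa}=\kappa$, that $\lambda=\kappa^+$, and that:
\begin{enumerate}[(1)]
\item $\kappa^+\rightarrow(\kappa^+,(\kappa+n)_k)^2$ holds for all $n,k<\omega$;
\item $\onto(J^{\bd}[\kappa^+],\kappa^+)$ fails.
\end{enumerate}
\end{mainthm}

The starting point is the argument of \cite{Tod}. Say that a set of vertices $F$ \emph{covers} $X$ if every element of $X$ has a neighbour in $F$.
For a graph on $\omega_1$, either an uncountable independent set can be added by finite approximations that are separated by models,
or there are many finite covers, and an ultrafilter turns these into cliques.
Two things go wrong at $\kappa^+$. The approximations are infinite, and no general theorem preserves $\kappa^+$ along their iteration.
The covers are infinite too, and there need not be a countably complete ultrafilter to apply to them.

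We meet the first difficulty with an iteration along which a supercompactness embedding keeps lifting.
For the second, we study the quotient forcing that lifts the embedding.
It turns out that a single vertex of one cover can be made adjacent to \emph{all} vertices of another cover, and this replaces the ultrafilter.

Several ingredients have precedents.
Laver and Shelah \cite{LS} used a large cardinal to control an iteration with countable conditions.
Our side conditions act on many coordinates at once, as in the work of Mitchell \cite{Mit} and of Asper\'o and Mota \cite{AM}; see \cite{Asp} for ${<}\kappa$-supports.
They carry local measures, as in Radin forcing \cite{Rad}.
Lemma~\ref{duality} is modelled on Foreman's duality theorem \cite{For}.
Clause~(2) of Theorem~\ref{thmb} is close in spirit to the principle $(**)$ of Moore and Todor\v{c}evi\'c \cite{MT}, whose consistency has been announced by Neeman.
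We make no use of that principle.

\subsection{Organization of this paper}
In Section~\ref{iteration}, we define the iteration and its master conditions.

In Section~\ref{tasks}, we describe the tasks that a single stage may be given.

In Section~\ref{preservation}, we prove that the embedding lifts through every iteration of tasks.

In Section~\ref{quotient}, we establish a substitute for closure in the quotient forcing.

In Section~\ref{cliques}, we find long cliques in any graph that does not give rise to a task.

In Section~\ref{model}, we build the model and prove Theorems \ref{thma} and~\ref{thmb}.

\subsection{Notation and conventions}\label{nandc}
Fix $\lambda$ as in Theorem~\ref{thmb}, and an elementary embedding $j:V\rightarrow M$ with critical point $\lambda$ such that $j(\lambda)>\lambda^+$ and ${}^{\lambda^+}M\s M$.
Let $\Lambda$ be the set of inaccessibles in the interval $(\kappa,\lambda)$.
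The sets $V_\xi$ and $H_\Omega$ are always those of the ground model.
Stronger conditions are smaller, and names for subsets of ground model sets are taken to be nice.

For a set of pairs $a$, we write $a_i:=\{y\mid(i,y)\in a\}$.
Inclusions and unions of quadruples are understood componentwise.
A filter $G$ \emph{absorbs} a quadruple $s$ if $s\s p$ for some $p\in G$.
We freely pass to a generic extension in order to show that some object exists in $V$.

\section{The iteration}\label{iteration}
In this section we define a poset that adds an independent set at each coordinate.
A condition may promise to avoid a null set of vertices, and it may post guards that restrict later promises.

\begin{defn} A \emph{point} is a triple $y=(\delta,\beta,z)$ with $\delta\in\Lambda$, $\delta\le\beta<\lambda$ and $z\in V_\lambda$.
Its \emph{position} is $\delta(y):=\delta$, and we let $\beta(y):=\beta$. The set of all points is denoted by $\Sigma$.
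Write $y\lhd y'$ iff $y\in V_{\delta(y')}$. A set of points is \emph{separated} if it is linearly ordered by $\lhd$.
\end{defn}

Note that $j(\Sigma)\cap V_\lambda=\Sigma$. Every $y^*\in j(\Sigma)$ of position $\lambda$ has a \emph{derived measure} $D:=\{A\s\Sigma\mid y^*\in j(A)\}$.
This is a $\lambda$-complete ultrafilter, and any set of points whose positions are bounded in $\lambda$ is $D$-null.
In a forcing extension, \emph{$D$-null} means covered by a $D$-null set from $V$.

\begin{defn}\label{defP} Let $\gamma\le\lambda^+$. An \emph{iteration} of length $\gamma$ is a sequence $\langle(D_i,\dot S_i,\dot E_i)\mid i<\gamma\rangle$,
where $D_i$ is a derived measure, and $\dot S_i$ and $\dot E_i$ are $\PP_i$-names for a subset of $\Sigma$ and a graph on $\Sigma$, respectively.
The posets are defined recursively, as follows.

A \emph{promise} is a set $b\s\gamma\times\Sigma$ such that each $b_i$ is $D_i$-null and,
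for each $\delta\in\Lambda$, at most $2^\delta$ many $i$ are such that $b_i$ has a point of position $\delta$.
A \emph{precondition} is a quadruple $p=(c,h,f,b)$ such that:
\begin{enumerate}
\item $c\in\col(\kappa,{<}\lambda)$ and $b$ is a promise;
\item $h\in[\gamma\times\Sigma]^{<\kappa}$, each $h_i$ is separated, and $h\cap b=\emptyset$;
\item $f$ is a partial function on $\gamma\times\Lambda$. The elements $(i,\delta)$ of its domain are called \emph{guards}.
Fewer than $\kappa$ many positions $\delta$ occur in guards, each with at most $2^\delta$ many $i$;
\item for every guard $(i,\delta)$:
\begin{itemize}
\item $f(i,\delta)$ is a $\kappa$-complete, possibly improper, ideal over $\Sigma\cap V_\delta$
that contains $b_i\cap V_\delta$, as well as $\{y\in\Sigma\cap V_\delta\mid\delta(y)<\xi\}$ for all $\xi<\delta$;
\item every $y\in h_i$ satisfies $y\in V_\delta$ or $\delta(y)>\delta$.
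\end{itemize}
\end{enumerate}
The restriction $p\restriction i$ keeps $c$ and discards the coordinates $\ge i$ from $h$, $f$ and $b$.
The poset $\PP_\gamma$, ordered by reverse inclusion, consists of the preconditions $p$ such that:
\begin{enumerate}[resume]
\item for every $i<\gamma$, $p\restriction i$ belongs to $\PP_i$ and forces that $h_i$ is an $\dot E_i$-independent subset of $\dot S_i$.
\end{enumerate}
\end{defn}

We write $p=(c^p,h^p,f^p,b^p)$ and identify a promise $b$ with $(\emptyset,\emptyset,\emptyset,b)$.
Let $b^{\ge\epsilon}:=\{(i,y)\in b\mid\delta(y)\ge\epsilon\}$.
For a generic $G\s\PP_\gamma$ and $i<\gamma$, the set $H^G_i:=\bigcup_{p\in G}h^p_i$ is a separated independent subset of $S_i$.
By induction on the coordinates, a precondition $s$ is a condition as soon as, for each $i$, some condition $p\s s$ has $h^p_i=h^s_i$.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}[(1)]
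\item If $p\in\PP_\gamma$, and $q\le p\restriction i$ in $\PP_i$, then $q\cup p\in\PP_\gamma$. So $\PP_i$ is a complete suborder of $\PP_\gamma$.
\item The union of a decreasing sequence of fewer than $\kappa$ conditions is a condition.
\item $\PP_\gamma$ has size at most $\lambda^+$ and the $\lambda^+$-cc. Also, $\PP_{\lambda^+}=\bigcup_{\gamma<\lambda^+}\PP_\gamma$.
\item For every promise $b$, every generic filter absorbs $b^{\ge\epsilon}$ for some $\epsilon<\lambda$.
\item Let $\langle\mathcal B_\xi\mid\xi<\lambda\rangle$ be an increasing continuous sequence of sets of promises, each of size less than $\lambda$, with $|\mathcal B_\delta|\le\delta$ for all $\delta\in\Lambda$.
Then $\{(i,y)\mid (i,y)\in\bigcup\mathcal B_{\delta(y)}\}$ is a promise.
\end{enumerate}
\end{lemma}
\begin{proof} Clauses (1) and (2) are immediate.

(3) Every promise has size at most $\lambda$, so only the chain condition needs an argument.
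Given $\lambda^+$ many conditions, we may assume that a single $\rho<\lambda$ is such that, in each of them, $c$, the points of $h$ and the positions of the guards lie in $V_\rho$.
The quadruple $(c,h,f,b\cap(\gamma\times V_\rho))$ mentions fewer than $\lambda$ coordinates.
By the $\Delta$-system lemma, for two of the conditions these quadruples have the same $c$ and agree on all coordinates that both mention.
The union of these two conditions is a condition.

(4) If $\epsilon$ exceeds the positions occurring in $h^p$ and $\dom(f^p)$, then $p\cup b^{\ge\epsilon}$ is a condition.

(5) The bound on the number of coordinates is clear.
The $\lambda^{\text{th}}$ term of the image of our sequence under $j$ is $\{j(b)\mid b\in\bigcup_{\xi<\lambda}\mathcal B_\xi\}$.
Each $D_i$ is derived from a point of position $\lambda$ that lies in none of the corresponding sets $j(b_i)$, so all sections are null.
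\end{proof}

From now on, $\gamma<\lambda^+$, unless stated otherwise.

\begin{defn} The \emph{master condition} is $m_\gamma:=(\emptyset,\emptyset,f,b)$, where:
\begin{itemize}
\item $\dom(f):=\{(j(i),\lambda)\mid i<\gamma\}$, and $f(j(i),\lambda)$ is the ideal of $D_i$-null sets;
\item $b:=\bigcup\{j(e)^{\ge\lambda}\mid e\text{ is a promise of }\PP_\gamma\}$.
\end{itemize}
For $r\le m_\gamma$ in $j(\PP_\gamma)$, let $r^-$ be the part of $r$ below $\lambda$, pulled back by $j$. That is, $c^{r^-}:=c^r\cap V_\lambda$ and, for $i<\gamma$ and $\delta<\lambda$,
$$h^{r^-}_i:=h^r_{j(i)}\cap V_\lambda,\qquad f^{r^-}(i,\delta):=f^r(j(i),\delta),\qquad b^{r^-}_i:=b^r_{j(i)}\cap V_\lambda.$$
Let $\supp(r):=\{i<\gamma\mid h^r_{j(i)}\neq\emptyset\}$.
For a precondition $p$, a pair $(i,y)\in h^p$ is \emph{pending} for $(r,p)$ if $i\in\supp(r)$ and $y\notin h^r_{j(i)}$.
\end{defn}

There are at most $\lambda^+$ many promises. So $m_\gamma$ belongs to $M$, and it is a condition of $j(\PP_\gamma)$ because $\lambda^+<j(\lambda)$.
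Also, $m_\gamma\restriction j(i)=m_i$.
The guards of $m_\gamma$ ensure that $r^-$ is a precondition, and that every point of $h^r_{j(i)}\setminus V_\lambda$ has position greater than $\lambda$.

\begin{lemma}\label{amalgam} Suppose that $r\le m_\gamma$, and that $p$ is a precondition with $r^-\s p$. Then $r\cup j(p)$ is a condition of $j(\PP_\gamma)$ in each of the following cases:
\begin{enumerate}[(1)]
\item $h^p=h^{r^-}$;
\item $p$ is a condition, and nothing is pending for $(r,p)$.
\end{enumerate}
\end{lemma}
\begin{proof} The first three components of $p$ have size less than $\lambda$, so $j$ only renames their coordinates.
As for the fourth, $j(b^p)^{\ge\lambda}\s b^r$, the remainder of $j(b^p)$ lives on coordinates in the range of $j$, and $j(b^p_i)\cap V_\lambda=b^p_i$.
So $r\cup j(p)$ agrees with $r$ at all coordinates outside the range of $j$.

Consider a coordinate $j(i)$. Inside $V_\lambda$, the union agrees with $p$ at $i$.
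The remaining points of $h^r_{j(i)}$ have position above $\lambda$, so they avoid $j(b^p_i)$ and lie above all points and guards of $p$.
The guard at $\lambda$ accepts $b^p_i$, since this set is null.
A guard above $\lambda$ accepts the new promise, since we only added points of position below $\lambda$ to the old one.
Thus $r\cup j(p)$ is a precondition.
Each section of its $h$-part is a section of $h^r$ or, in Case~(2), of the $h$-part of the condition $j(p)$. So it is a condition.
\end{proof}

In particular, $m_\gamma$ is compatible with $j(p)$ for every $p\in\PP_\gamma$.

\begin{defn} $\PP_\gamma$ is \emph{mastered} if, for every $q\le m_\gamma$ and every dense open $\mathcal D\s\PP_\gamma$,
there is a $p\in\mathcal D$ such that $q^-\s p$ and $j(p)$ is compatible with $q$.
\end{defn}

Suppose that $\PP_\gamma$ is mastered. Then $j$ induces a complete embedding of $\PP_\gamma$ into the Boolean completion of $j(\PP_\gamma)$ below $m_\gamma$.
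For a generic $G\s\PP_\gamma$, the quotient is
$$\QQ:=\{r\le m_\gamma\mid r\text{ is compatible with }j(p)\text{ for all }p\in G\}.$$
We shall use the following facts.
\begin{enumerate}[label={(Q\arabic*)}]
\item Forcing with $\QQ$ over $V[G]$ yields a $V$-generic $G^*\s j(\PP_\gamma)$, and $j$ lifts to $j:V[G]\rightarrow M[G^*]$.
Every $V$-generic filter containing $m_\gamma$ arises in this way.
\item If $r\le m_\gamma$ is compatible with $j(p)$, then $r\in\QQ$ for some generic $G\ni p$.
\item If $r\in\QQ$ and $p\in G$, then $r$ and $j(p)$ have a common extension in $\QQ$. Moreover, $G$ absorbs $r^-$.
\item In $V[G]$, $\lambda=\kappa^+$ and $\kappa^{<\kappa}=\kappa$. Every set of fewer than $\kappa$ elements of $M$ that lies in $V[G^*]$ belongs to $M$.
\end{enumerate}
The second part of (Q3) holds because densely many conditions below $r$ extend some $j(p)$ with $r^-\s p$.
For (Q4), $\lambda$ remains regular since it is the critical point of the lifted embedding,
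the L\'evy collapse takes care of the cardinals below it, and $j(\PP_\gamma)$ is ${<}\kappa$-closed in $V$.
The other statements hold for any quotient.

\section{Seeds and tasks}\label{tasks}
In this section, $\PP_\gamma$ is mastered. We describe the permitted choices for $(D_\gamma,\dot S_\gamma,\dot E_\gamma)$.
The measure will be derived from a point that codes most of a condition of the quotient.

Fix an injection $\varphi:\gamma\rightarrow\lambda$. For a limit ordinal $\rho<\lambda$, call a precondition $(c,h,f,b)$ \emph{$\rho$-tame} if:
\begin{itemize}
\item $c\s V_\rho$, the points of $h$ lie in $V_\rho$, and all positions occurring in $\dom(f)$ and $b$ are below $\rho$;
\item $\varphi$ maps all coordinates occurring in $h$, $\dom(f)$ and $b$ into $\rho$;
\item for all $i$ and $\delta$, $b_i$ contains all or none of the points of position $\delta$ outside $V_\rho$.
\end{itemize}
Such a precondition is coded by a single element of $V_{\rho+\omega}$.
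By reading codes off the third component of a point, we obtain a map $t=t_\gamma$ from $\Sigma$ to the preconditions with the following property.
For every $\rho$-tame $s$, every $\delta\in\Lambda$ and every $\beta\in[\delta,\rho)$,
there is a point $y\in V_{\rho+\omega}$ with $\delta(y)=\delta$, $\beta(y)=\beta$ and $t(y)=s$.

\begin{defn} A \emph{seed} is a pair $(y^*,r^*)$ such that $y^*\in j(\Sigma)$ has position $\lambda$, $r^*\le m_\gamma$,
and $r^*=j(t)(y^*)\cup e^*$ for some promise $e^*$ of $j(\PP_\gamma)$ all of whose points are $\lhd$-above $y^*$.
Its \emph{measure} is the one derived from $y^*$.
\end{defn}

\begin{lemma}\label{seeds} For all $r\le m_\gamma$ and $u\in[\lambda,j(\lambda))$, there is a seed $(y^*,r^*)$ with $\beta(y^*)=u$ and $r^*\le r$.
Moreover, $r^*$ is obtained from $r$ by enlarging $b^r$ at positions that already occur in $b^r$.
\end{lemma}
\begin{proof} Work in $M$. By closing off, find $\rho\in(u,j(\lambda))$ of countable cofinality such that
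$c^r$, the points of $h^r$ and the positions of the guards of $r$ lie in $V_\rho$,
and $j(\varphi)$ maps into $\rho$ every coordinate that $r$ uses at a position below $\rho$.
Whenever $b^r_i$ has a point of position $\delta<\rho$, add to $b^r_i$ all points of position $\delta$ outside $V_\rho$.
The result is a condition $r^*$.
Set $e^*:=(b^r)^{\ge\rho}$. Removing $e^*$ from $r^*$ leaves a $\rho$-tame precondition,
which is $j(t)(y^*)$ for some $y^*\in V_{\rho+\omega}$ with $\delta(y^*)=\lambda$ and $\beta(y^*)=u$.
The positions occurring in $e^*$ are inaccessible, so they exceed $\rho+\omega$.
\end{proof}

For the rest of this section, $(y^*,r^*)$ is a seed with measure $D$.

\begin{lemma}\label{los} Let $p\in\PP_\gamma$, and let $\dot W$ name a subset of $\Sigma$.
Suppose that every condition that includes $j(p)\cup r^*$ forces $y^*\notin j(\dot W)$.
Then there are an $A\in D$ and a promise $e$ such that, for all $y\in A$,
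every condition that includes $p\cup t(y)\cup e^{\ge\delta(y)}$ forces $y\notin\dot W$.
\end{lemma}
\begin{proof} Let $A$ be the set of all $y$ for which there is a promise $e_y$, all of whose points are $\lhd$-above $y$,
such that every condition that includes $p\cup t(y)\cup e_y$ forces $y\notin\dot W$.
The promise $e^*$ witnesses that $y^*\in j(A)$.
By Lemma~\ref{basic}(5), applied to $\mathcal B_\xi:=\{e_y\mid y\in A\cap V_\xi\}$, the set $e:=\bigcup_{y\in A}e_y$ is a promise.
It is as sought, since $e_y\s e^{\ge\delta(y)}$.
\end{proof}

Given a generic $G\s\PP_\gamma$, let $T:=\{y\in\Sigma\mid G\text{ absorbs }t(y)\}$.

\begin{lemma}\label{duality} In $V[G]$, suppose that $r^*\in\QQ$ and $W\s T$.
Then $W$ is $D$-null iff $r^*\Vdash_\QQ y^*\notin j(W)$. In particular, $T$ is not $D$-null.
\end{lemma}
\begin{proof} The forward implication is clear. For the converse, pick $p\in G$ forcing the right-hand side.
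By (Q1), Lemma~\ref{los} applies, and we let $A$ and $e$ be given by it.
Pick $\epsilon$ such that $G$ absorbs $e^{\ge\epsilon}$.
If $y\in A\cap T$ and $\delta(y)\ge\epsilon$, then $G$ absorbs $p\cup t(y)\cup e^{\ge\delta(y)}$, and hence $y\notin W$. So $W$ is null.
Finally, $r^*$ forces $y^*\in j(T)$, because $j(t)(y^*)\s r^*$.
\end{proof}

\begin{defn}\label{defsafe} A set $F\in[j(\Sigma)]^{<\kappa}$ is \emph{remote} if it is separated, its points have positions above $\lambda$,
and it is disjoint from $j(Z)$ for every $D$-null $Z\in V$.

In $V[G]$, let $S\s T$ and let $E$ be a graph on $\Sigma$. The pair $(S,E)$ is \emph{safe} if,
whenever $F$ is remote and $r\in\QQ$ forces $F\s j(S)$, the following set is $D$-null:
$$Z(r,F):=\{y\in S\mid r\Vdash_\QQ\text{``}y\text{ has a }j(E)\text{-neighbour in }F\text{''}\}.$$
A \emph{task} for $\PP_\gamma$ consists of a seed together with names $\dot S,\dot E$ that are forced to form a safe pair.
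\end{defn}

For instance, any seed together with the empty set and the empty graph is a task. We call such a task \emph{trivial}.

\begin{defn} An iteration of length $\gamma$ is \emph{admissible} if, for every $i<\gamma$,
$\PP_i$ is mastered, and $D_i,\dot S_i,\dot E_i$ are the measure and the names of a task for $\PP_i$.
\end{defn}

\section{Preservation}\label{preservation}
The goal of this section is the following theorem. It implies that one may go on choosing tasks for $\lambda^+$ many stages.

\begin{thm}\label{mastered} If an iteration of length $\gamma<\lambda^+$ is admissible, then $\PP_\gamma$ is mastered.
\end{thm}

Fix such an iteration, and a large enough regular cardinal $\Omega$.

\begin{defn} A \emph{filtration} is an increasing continuous sequence $\vec N=\langle N_\xi\mid\xi<\lambda\rangle$ in $V$ of elementary submodels of $H_\Omega$ such that:
\begin{itemize}
\item $N_0$ contains $\kappa$, the iteration, $\langle t_i\mid i<\gamma\rangle$ and $j\restriction H_{\lambda^{++}}$;
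\item $\kappa\cup V_\xi\s N_\xi$, $[N_\xi]^{<\kappa}\s N_{\xi+1}$ and $|N_\xi|\le\beth_{\kappa+\xi}$ for all $\xi<\lambda$.
\end{itemize}
For $i\le\gamma$ and a generic $G\s\PP_i$, an ordinal $\delta<\lambda$ is \emph{closed} (for $G$) if $i\in N_\delta$, $\cf^V(\delta)\ge\kappa$ and $N_\delta[G]\cap V=N_\delta$.
\end{defn}

Any prescribed element of $H_\Omega$ may be put into $N_0$.
If $\cf(\delta)\ge\kappa$, then $N_\delta$ is closed under sequences of length less than $\kappa$.
By the $\lambda^+$-cc, $N:=\bigcup_{\xi<\lambda}N_\xi$ satisfies $N[G]\cap V=N$.
So if $\PP_i$ is mastered, then there are cofinally many closed ordinals.

Fix a filtration $\vec N$ and an ordinal $\epsilon<\lambda$. For $\ell\le\gamma$, the following is a promise, by Lemma~\ref{basic}(5):
$$b[\ell]:=\{(i,y)\in\ell\times\Sigma\mid\delta(y)\ge\epsilon\text{ and }(i,y)\in e\text{ for some promise }e\in N_{\delta(y)}\}.$$

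\begin{lemma}\label{good} Suppose that $p\in\PP_\ell$, $b[\ell]\s p$, $(i,y)\in h^p$, $\delta:=\delta(y)\ge\epsilon$ and $i\in N_\delta$. Then:
\begin{enumerate}[(1)]
\item $p\restriction i$ forces that $\delta$ is closed, and that $y$ lies in no $D_i$-null set from $N_\delta[\dot G]$;
\item for no $i'\in N_\delta\cap i$ does $h^p_{i'}$ have a point of position $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof} Since $h^p\cap b[\ell]=\emptyset$, the point $y$ lies in every $A\in D_i\cap N_\delta$.
Let $G\s\PP_i$ be generic with $p\restriction i\in G$. As $y\in S_i$, $G$ absorbs $t_i(y)$.

(1) Let $\tau\in N_\delta$ name an ordinal below $\lambda$, and let $\dot W$ name $\{x\in\Sigma\mid\delta(x)\le\tau\}$.
By (Q1), $m_i$ forces $j(\tau)<\lambda$. So Lemma~\ref{los} applies to $\dot W$ and the empty condition,
and by elementarity we may take its $A$ and $e$ in $N_\delta$.
Then $y\in A$ and $e^{\ge\delta}\s b[i]$. It follows that $y\notin W$, that is, $\tau^G<\delta$.
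By the $\lambda^+$-cc, every element of $N_\delta[G]\cap V$ has the form $g(\tau^G)$ for such a $\tau$ and a function $g\in N_\delta$ with domain $\lambda$.
So $\delta$ is closed. Consequently, every null set from $N_\delta[G]$ is covered by a null set from $N_\delta$, and hence misses $y$.

(2) If $(y^*,r^*)$ is the seed of stage $i$, then $j(t_i)(y^*)$ has the guard $(j(i'),\lambda)$.
So the set of all $x$ such that $t_i(x)$ has the guard $(i',\delta(x))$ lies in $D_i\cap N_\delta$.
Therefore $p\restriction i$ is compatible with a condition having the guard $(i',\delta)$, and Definition~\ref{defP}(iv) gives the conclusion.
\end{proof}

\begin{defn} Let $\ell\le\gamma$. A pair $(r,p)$ is \emph{aligned}, of length $\ell$, if:
\begin{itemize}
\item $r\le m_\ell$ in $j(\PP_\ell)$, $p\in\PP_\ell$, and $r^-\cup b[\ell]\s p$;
\item every pending $(i,y)$ satisfies $\delta(y)\ge\epsilon$ and $r\in N_{\delta(y)}$.
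\end{itemize}
\end{defn}

The union of a decreasing sequence of fewer than $\kappa$ aligned pairs is aligned.
Indeed, whatever is pending for the union is pending for a tail of the sequence, and $N_{\delta(y)}$ is closed under short sequences.

\begin{lemma}\label{catchup} Suppose that $\ell\le\gamma$, $\PP_\ell$ is mastered, $G\s\PP_\ell$ is generic, and $\delta\ge\epsilon$ is closed.
Let $r\in\QQ\cap N_\delta$, and let $p\in G$ include $b[\ell]$.
Then there is an aligned pair $(r',p')$ with $r'\le r$, $p'\le p$ and $r'\in N_\delta$, such that every pending $(i,y)$ has $\delta(y)\ge\delta$.
\end{lemma}
\begin{proof} We choose decreasing sequences of conditions $r_n\in\QQ\cap N_\delta$ and $p_n\in G$, starting with $r$ and $p$.
Given $r_n$ and $p_n$, let
$$w:=\{(i,y)\in h^{p_n}\mid i\in N_\delta,\ \delta(y)<\delta\}.$$
If $(i,y)\in w$, then $y$ is the only point of $H_i^G$ at its position, so that $y\in N_\delta[G]\cap V=N_\delta$. Hence $w\in N_\delta$.
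By (Q3), some extension $r_{n+1}$ of $r_n$ in $\QQ$ has $w\s h^{r_{n+1}^-}$.
By the elementarity of $N_\delta[G]$, we may take $r_{n+1}\in N_\delta$.
Using (Q3) again, pick $p_{n+1}\le p_n$ in $G$ that includes $r_{n+1}^-$.

Both sequences lie in $V$. Let $r'$ and $p'$ be their unions. Then $r'\in N_\delta$, and hence $\supp(r')\s N_\delta$.
By construction, no $(i,y)$ with $\delta(y)<\delta$ is pending.
\end{proof}

The preceding lemma does not claim that $r'$ is in $\QQ$. The next one makes up for that.

\begin{lemma}\label{settle} If $(r,p)$ is aligned, then $r$ is compatible with $j(p)$.
\end{lemma}
\begin{proof} By induction on the length $\ell\le\gamma$.

\begin{claim} Let $(r,p)$ be aligned of length $\ell$, and let $(i,y)$ be pending, with $\delta(y)$ minimal.
Then $(r,p)$ has an aligned extension $(r^+,p^+)$ with $y\in h^{r^+}_{j(i)}$.
\end{claim}
\begin{why} Set $\delta:=\delta(y)$. As $r\in N_\delta$, we have $\supp(r)\s N_\delta$.
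So Lemma~\ref{good} applies to all pending pairs, and in particular no two of them have the same position.
Set $\bar r:=r\restriction j(i)$. The pair $(\bar r,p\restriction i)$ is aligned.
By the induction hypothesis and (Q2), fix a generic $G\s\PP_i$ with $p\restriction i\in G$ and $\bar r\in\QQ$.

We first find a $\delta'>\delta$ that is closed for $G$, such that $y\in N_{\delta'}$,
and such that every other pending $(i',y')$ with $i'\ge i$ has $\delta(y')\ge\delta'$.
If there are no such $(i',y')$, then any large enough closed ordinal will do.
Otherwise, take the one of least position and let $\delta':=\delta(y')$.

$\br$ If $i'=i$, then $\delta'$ is closed by Lemma~\ref{good}(1), and $y\in V_{\delta'}\s N_{\delta'}$.

$\br$ If $i'>i$, then extend $G$ to a generic $G'\s\PP_{i'}$ containing $p\restriction i'$.
By Lemma~\ref{good}(1), $\delta'$ is closed for $G'$, and hence for $G$.
Since $y$ is the only point of $H^{G'}_i$ of position $\delta$, it lies in $N_{\delta'}[G']\cap V=N_{\delta'}$.

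Next, let $F:=h^r_{j(i)}\setminus V_\lambda$. As $r\le m_\ell$, this set is remote, and $\bar r$ forces $F\s j(S_i)$.
By safety, $Z(\bar r,F)$ is null. It belongs to $N_\delta[G]$, so Lemma~\ref{good}(1) gives $y\notin Z(\bar r,F)$.
Thus some $\QQ$-generic filter contains $\bar r$ and gives $y$ no neighbour in $F$.
The other points of $h^r_{j(i)}$ lie, together with $y$, in the independent set $h^p_i$.
So there is an $r_1\le\bar r$ in $\QQ$ which forces, over $M$, that $h^r_{j(i)}\cup\{y\}$ is a $j(\dot E_i)$-independent subset of $j(\dot S_i)$.
By elementarity, we may take $r_1\in N_{\delta'}$.

Apply Lemma~\ref{catchup} to $r_1$, $p\restriction i$ and $\delta'$, obtaining $(r',p')$ of length $i$.
Let $p^+:=p'\cup p$, and let $r^+$ be $r'\cup r$ with $(j(i),y)$ added to its $h$-part.
The point $y$ respects the points, guards and promise of $r$ at $j(i)$, because $y\in V_\lambda$ and $r^-\s p$.
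So $r^+$ is a condition. It lies in $N_{\delta'}$, and $(r^+)^-\s p^+$.
Finally, whatever is pending for $(r^+,p^+)$ has position at least $\delta'$.
Below coordinate $i$ this is by Lemma~\ref{catchup}, and elsewhere it is by the choice of $\delta'$.
\end{why}

Given an aligned pair $(r_0,p_0)$ of length $\ell$, build a decreasing sequence of aligned pairs $(r_\nu,p_\nu)$, taking unions at limits.
As long as something is pending for $(r_\nu,p_\nu)$, let $(i_\nu,y_\nu)$ be the pending pair of least position, and use the claim to define the next pair.

Suppose that this goes on for all $\nu<\kappa$. The pairs $(i_\nu,y_\nu)$ are distinct.
For a limit $\nu$, the pair $(i_\nu,y_\nu)$ belongs to $h^{p_{\nu'}}$ for some $\nu'<\nu$.
By Fodor's lemma, a single $h^{p_{\nu'}}$ then has size $\kappa$. This is a contradiction.
So nothing is pending at some stage $\nu<\kappa$, and $r_\nu\cup j(p_\nu)$ is a condition by Lemma~\ref{amalgam}(2).
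\end{proof}

\begin{proof}[Proof of Theorem~\ref{mastered}]
Let $q\le m_\gamma$, and let $\mathcal D$ be dense open. By extending $q$, we may assume that $q\in j(\mathcal D)$.
Take a filtration with $q\in N_0$, and take $\epsilon$ above the positions occurring in $h^{q^-}$ and $\dom(f^{q^-})$.
Then $s:=q^-\cup b[\gamma]$ is a precondition.
By Lemma~\ref{amalgam}(1), $q\cup j(s)$ is a condition, and it lies in $j(\mathcal D)$.
At each coordinate from $j(\supp(q))=j[\supp(q)]$, all points of its $h$-part other than those of $j(s)$ have position above $\lambda$.

By elementarity, there is a $p\in\mathcal D$ with $s\s p$ such that $\delta(y)\ge\epsilon$ for all $i\in\supp(q)$ and $y\in h^p_i\setminus h^s_i$.
As $q\in N_0$, the pair $(q,p)$ is aligned. Now appeal to Lemma~\ref{settle}.
\end{proof}

\section{The quotient}\label{quotient}
In this section and the next, we fix an admissible iteration of length $\gamma$ and a generic $G\s\PP_\gamma$, and we work in $V[G]$.
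The quotient $\QQ$ need not be closed, but the following lemma will be enough for us.
Call $\epsilon$ \emph{suitable} for a filtration $\vec N$ if $G$ absorbs the corresponding promise $b[\gamma]$.
By Lemma~\ref{basic}(4), all large enough $\epsilon<\lambda$ are suitable.

\begin{lemma}\label{fusion} Suppose that:
\begin{itemize}
\item $\epsilon$ is suitable for $\vec N$, and $\theta<\kappa$;
\item $\langle\delta_k\mid k\le\theta\rangle$ is a nondecreasing sequence of closed ordinals, with $\delta_0\ge\epsilon$;
\item $r\in\QQ\cap N_{\delta_0}$;
\item for each $k<\theta$, $O_k\s\QQ$ is open, and every $r'\le r$ in $\QQ\cap N_{\delta_k}$ has an extension in $O_k\cap N_{\delta_{k+1}}$.
\end{itemize}
Then $r$ has an extension in $\QQ\cap N_{\delta_\theta}$ that lies in $O_k$ for all $k<\theta$.
\end{lemma}
\begin{proof} Suppose not. The sequence of ordinals lies in $V$. Pick $p\in G$ that includes $b[\gamma]$ and forces the hypotheses as well as the failure of the conclusion.
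In $V$, we construct a decreasing sequence $\langle(r_k,p_k)\mid k\le\theta\rangle$ of aligned pairs below $(r,p)$, with $r_k\in N_{\delta_k}$.

The first pair is given by Lemma~\ref{catchup}, and at limits we take unions.
Given $(r_k,p_k)$ with $k<\theta$, use Lemma~\ref{settle} and (Q2) to pass to a generic $G'\ni p_k$ whose quotient contains $r_k$.
In $V[G']$, pick $r'\le r_k$ in $O_k\cap N_{\delta_{k+1}}$, and pick $p'\le p_k$ in $G'$ forcing $r'\in\dot O_k$.
Let $(r_{k+1},p_{k+1})$ be given by Lemma~\ref{catchup}, applied to $r'$, $p'$ and $\delta_{k+1}$.

At the end, pass to a generic containing $p_\theta$ whose quotient contains $r_\theta$.
There, $r_\theta$ lies in every $O_k$, since these sets are open. This contradicts the choice of $p$.
\end{proof}

From here on, an \emph{ideal} is a proper $\lambda$-complete ideal over $\lambda$ that contains the bounded sets.
For $r\in\QQ$ and a $\QQ$-name $\dot U$ for a subset of $\lambda$, let
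$$\out(r,\dot U):=\{\beta<\lambda\mid r\Vdash_\QQ\beta\notin\dot U\}.$$
The next lemma concerns a cofinal set that is generically split into fewer than $\kappa$ pieces.
It says that, after discarding some of the pieces, only a small set can be forced out of any of the remaining ones.

\begin{lemma}\label{ideal} Suppose that $A\s\lambda$ is cofinal, $\theta<\kappa$, and $r\in\QQ$ forces $A\s\bigcup_{k<\theta}\dot U_k$.
Then there are $\bar r\le r$ in $\QQ$, $L\s\theta$, $\bar A\s A$ and an ideal $I$ such that:
\begin{enumerate}[(1)]
\item $\lambda\setminus\bar A\in I$, and $\bar r$ forces $\bar A\s\bigcup_{k\in L}\dot U_k$;
\item $\out(r',\dot U_k)\in I$ for all $k\in L$ and all $r'\le\bar r$ in $\QQ$.
\end{enumerate}
\end{lemma}
\begin{proof} Take a filtration such that $N_0$ contains $r$ and names for $A$ and $\langle\dot U_k\mid k<\theta\rangle$.
Take a suitable $\epsilon$ and a closed $\delta\ge\epsilon$. Pick $\beta\in A$ above $\sup(N_\delta\cap\lambda)$.
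Let $O_k$ consist of all $r'\in\QQ$ such that either $r'$ forces $\beta\notin\dot U_k$, or no extension of $r'$ in $\QQ\cap N_\delta$ does so.
By Lemma~\ref{fusion}, with all $\delta_k$ equal to $\delta$, some $\bar r\le r$ in $\QQ\cap N_\delta$ lies in every $O_k$. Set
$$L:=\{k<\theta\mid\beta\notin\out(\bar r,\dot U_k)\}\quad\text{and}\quad\bar A:=A\cap\bigcap\nolimits_{k\in\theta\setminus L}\out(\bar r,\dot U_k).$$
Then $L\in N_\delta$, $\bar A\in N_\delta[G]$ and $\beta\in\bar A$.

Consider the family consisting of the bounded sets, the set $\lambda\setminus\bar A$, and the sets listed in Clause~(2).
It suffices to show that $\kappa$ many of its members never cover $\lambda$.
Otherwise, as $\kappa\s N_\delta$, elementarity gives a member that lies in $N_\delta[G]$ and contains $\beta$.
It is not bounded, by the choice of $\beta$, and it is not $\lambda\setminus\bar A$.
So it is $\out(r',\dot U_k)$ for some $k\in L$ and some $r'\le\bar r$ in $\QQ\cap N_\delta[G]=\QQ\cap N_\delta$.
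This contradicts $\bar r\in O_k$.
\end{proof}

\begin{defn} Let $\vec N$ be a filtration and let $I$ be an ideal. A set $F\in[\lambda]^{<\kappa}$ is \emph{$(\vec N,I)$-sparse above $\epsilon$}
if, for every $\beta\in F$, there is a closed $\delta$ such that $\epsilon\le\delta\le\beta$, $F\cap\beta\s\delta$, and $\beta$ lies in no member of $I\cap N_\delta[G]$.
\end{defn}

\begin{lemma}\label{stretch} Suppose that $r\in\QQ$, and that $I$ is an ideal containing $\out(r',\dot U)$ for all $r'\le r$ in $\QQ$.
Then there are a filtration $\vec N$ and an $\epsilon<\lambda$ such that, for every $F$ that is $(\vec N,I)$-sparse above $\epsilon$, some extension of $r$ in $\QQ$ forces $F\s\dot U$.
\end{lemma}
\begin{proof} Let $N_0$ contain $r$ and a name for $\dot U$, and let $\epsilon$ be suitable.
Given $F$, let $\langle\beta_k\mid k<\theta\rangle$ be its increasing enumeration, and let $\delta_k$ witness sparseness at $\beta_k$.
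Let $\delta_\theta\ge\epsilon$ be a closed ordinal above $F$. Set $O_k:=\{r'\in\QQ\mid r'\Vdash_\QQ\beta_k\in\dot U\}$.

If $r'\le r$ is in $\QQ\cap N_{\delta_k}$, then $\out(r',\dot U)\in I\cap N_{\delta_k}[G]$, so this set misses $\beta_k$.
Hence $r'$ has an extension in $O_k$. As $\beta_k<\delta_{k+1}$, it has one in $N_{\delta_{k+1}}$.
Now appeal to Lemma~\ref{fusion}.
\end{proof}

\section{From covers to cliques}\label{cliques}
Let $E$ be a graph on $\lambda$ in $V[G]$. Let $E^\Sigma$ be the graph on $\Sigma$ in which $y,y'$ are adjacent iff $\beta(y),\beta(y')$ are $E$-adjacent.
Call $E$ \emph{removable} if, for some seed, $T$ is not null and $(T,E^\Sigma)$ is safe.
Here is the combinatorial core of the paper.

\begin{thm}\label{core} If $E$ is not removable and has no independent set of size $\lambda$, then $E$ has a clique of order-type $\kappa+n$ for every $n<\omega$.
\end{thm}

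We first extract covers from the failure of safety.

\begin{lemma}\label{covers} Suppose that $E$ is not removable, and that $I$ is an ideal.
Then there is an $I$-positive set $A$ such that, for every bounded $X\s A$, every filtration $\vec N$ and every $\epsilon<\lambda$,
some set that is $(\vec N,I)$-sparse above $\epsilon$ covers $X$.
\end{lemma}
\begin{proof} The ideal $I$ has size at most $\lambda^+$. So after forcing with $\QQ$, the family $j[I]$ belongs to $M[G^*]$, and its union lies in $j(I)$.
Thus there is a $u\in[\lambda,j(\lambda))$ such that some condition of $\QQ$ forces $u\notin j(Z)$ for all $Z\in I$.
By Lemma~\ref{seeds} and the genericity of $G^*$ over $V$, there is a seed $(y^*,r^*)$ such that $\beta(y^*)=u$, $r^*\in\QQ$, and $r^*$ forces this.

By Lemma~\ref{duality}, $T$ is not null. Hence $(T,E^\Sigma)$ is not safe.
Fix a remote $F$ and an $r\in\QQ$ forcing $F\s j(T)$ such that $Z(r,F)$ is not null. Set
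$$A:=\{\beta(y)\mid y\in Z(r,F)\}.$$
If $A$ were in $I$, then $r^*$ would force $y^*\notin j(Z(r,F))$, contrary to Lemma~\ref{duality}. So $A$ is $I$-positive.

Let $X$, $\vec N$ and $\epsilon$ be given. Let $W$ be the set of all $y\in T$ such that $\delta(y)$ is not closed, or $\beta(y)$ lies in a member of $I\cap N_{\delta(y)}[G]$.

\begin{claim} $W$ is null.
\end{claim}
\begin{why} Let $G^*\ni r^*$, and set $N:=\bigcup_{\xi<\lambda}N_\xi$. The $\lambda^{\text{th}}$ model of $j(\vec N)$ is $j[N]$, and its extension by $G^*$ is $j[N[G]]$.
As $N[G]\cap V=N$, the ordinal $\lambda$ is closed in the sense of $M[G^*]$.
The members of $j(I)\cap j[N[G]]$ have the form $j(Z)$ with $Z\in I$, so they miss $u$.
Thus $y^*\notin j(W)$, and Lemma~\ref{duality} applies.
\end{why}

Now let $G^*\ni r$. As $F$ is remote, $F\s j(T)\setminus j(W)$.
So in $M[G^*]$, the set $\{\beta(x)\mid x\in F\}$ is $(j(\vec N),j(I))$-sparse above $\epsilon$.
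It covers $A$, and in particular it covers $X=j(X)$. The conclusion follows by elementarity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
An \emph{$n$-cover} of a bounded set $X\s\lambda$ is a family of fewer than $\kappa$ cliques, each of size $n$ and lying above $X$,
such that every element of $X$ is adjacent to all vertices of one of these cliques.

\begin{claim} For every $n<\omega$, there is a cofinal $A\s\lambda$ all of whose bounded subsets have $n$-covers.
\end{claim}
\begin{why} For $n=0$, take $A:=\lambda$ and the cover $\{\emptyset\}$.

Suppose that $A$ works for $n$. After forcing with $\QQ$, $A=j(A)\cap\lambda$ is a bounded subset of $j(A)$ in $M[G^*]$, so it has an $n$-cover with respect to $j(E)$.
By (Q4), we may fix $\langle K_k\mid k<\theta\rangle\in M$, with $\theta<\kappa$, and an $r\in\QQ$ which forces that this sequence lists such a cover.
Each $K_k$ is disjoint from $\lambda$.
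Let $\dot U_k$ name the set of all $\beta<\lambda$ that are adjacent to every vertex of $K_k$.
Let $\bar r$, $L$, $\bar A$ and $I$ be given by Lemma~\ref{ideal}.
Apply Lemma~\ref{covers} to $I$, and let $A'$ be the intersection of its outcome with $\bar A$.
This set is $I$-positive, and hence cofinal. We show that it works for $n+1$.

Let $X\s A'$ be bounded. Fix $k\in L$ and $r'\le\bar r$ in $\QQ$.
Let $\vec N$ and $\epsilon$ be given by Lemma~\ref{stretch} for $r'$ and $\dot U_k$, where we may assume that $\epsilon>\sup(X)$.
By Lemma~\ref{covers}, $X$ is covered by a set that is $(\vec N,I)$-sparse above $\epsilon$,
and some extension of $r'$ forces this set into $\dot U_k$.

So by density, if $G^*\ni\bar r$, then for every $k\in L$ there is an $F_k\in[U_k]^{<\kappa}$ that lies above $X$ and covers $X$. Consider
$$\mathcal K:=\{\{\beta\}\cup K_k\mid k\in L,\ \beta\in F_k\}.$$
This is a family of fewer than $\kappa$ many $j(E)$-cliques of size $n+1$, and it belongs to $M$ by (Q4).
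Every $\alpha\in X$ lies in $U_k$ for some $k\in L$, and has a neighbour $\beta\in F_k$. So $\alpha$ is adjacent to every vertex of $\{\beta\}\cup K_k$.
Thus $j(X)=X$ has an $(n+1)$-cover in $M[G^*]$, and by elementarity $X$ has one in $V[G]$.
\end{why}

Given $n$, let $A$ be as in the claim. As $\kappa^{<\kappa}=\kappa$, the Erd\H{o}s--Rado theorem gives $\kappa^+\rightarrow(\kappa^+,\kappa)^2$.
So $A$ contains a clique $X$ of order-type $\kappa$. Take an $n$-cover of $X$.
As $\kappa$ is regular, one of its cliques serves $\kappa$ many elements of $X$. Together they form a clique of order-type $\kappa+n$.
\end{proof}

\section{The model}\label{model}
In the next three lemmas, an admissible iteration of length $\gamma$ is given.
Once a task for $\PP_\gamma$ is chosen, $\PP_{\gamma+1}$ is defined, and it is mastered by Theorem~\ref{mastered}.
We write $H$ for the independent set added at coordinate $\gamma$.

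\begin{lemma}\label{large} Suppose that a task has been chosen, and that $p\in\PP_\gamma$ forces $\dot S'$ to be a subset of $\dot S_\gamma$ that is not null.
Then some extension of $p$ in $\PP_{\gamma+1}$ forces $|\dot H\cap\dot S'|=\lambda$.
\end{lemma}
\begin{proof} Let $q_0:=m_{\gamma+1}\cup j(p)$. In $M$, $q_0\restriction j(\gamma)$ forces that $j(\dot S')$ is not $j(D_\gamma)$-null.
So there are $r\le q_0\restriction j(\gamma)$ and a point $x\notin b^{q_0}_{j(\gamma)}$ with $\delta(x)>\lambda$ such that $r$ forces $x\in j(\dot S')$.
Adding $(j(\gamma),x)$ to the $h$-part of $r\cup q_0$ gives a condition.
Forcing below it, we obtain a generic for $\PP_{\gamma+1}$ containing $p$, and a lift of $j$ with $x\in j(H\cap S')$.
So the positions of the points of $H\cap S'$ are cofinal in $\lambda$.
\end{proof}

\begin{lemma}\label{graphstep} Let $p\in\PP_\gamma$, and let $\dot E$ name a graph on $\lambda$.
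Then there is a task for which some extension of $p$ in $\PP_{\gamma+1}$ forces that
$\dot E$ has an independent set of size $\lambda$, or has cliques of order-type $\kappa+n$ for all $n<\omega$.
\end{lemma}
\begin{proof} Let $G\ni p$ be generic. If the conclusion already holds in $V[G]$, then use a trivial task.
Otherwise, $E$ is removable, by Theorem~\ref{core}. Fix a seed witnessing this, and $p'\le p$ in $G$ forcing that it does.
Let $\dot S$ name $T$ if $p'$ is in the generic filter, and the empty set otherwise.
Together with the seed and a name for $E^\Sigma$, this is a task.
By Lemma~\ref{large}, some extension of $p'$ forces $|\dot H|=\lambda$.
As $H$ is separated, $\{\beta(y)\mid y\in H\}$ is then an $E$-independent set of size $\lambda$.
\end{proof}

\begin{lemma}\label{ontostep} Let $p\in\PP_\gamma$, and let $\dot d$ name a colouring $d:[\lambda]^2\rightarrow\lambda$.
Then there is a task for which some extension of $p$ in $\PP_{\gamma+1}$ forces that $\dot d$ does not witness $\onto(J^{\bd}[\lambda],\lambda)$.
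\end{lemma}
\begin{proof} The L\'evy collapse adds a function $g_\delta:\kappa\rightarrow\delta$ for each $\delta\in\Lambda$. For a point $y$, let $\sigma(y):=g_{\delta(y)}(0)$.
Let $(y^*,r^*)$ be the seed obtained by applying Lemma~\ref{seeds} to $m_\gamma$ and $\lambda$.
For $\xi<\lambda$, let $r_\xi$ be the extension of $r^*$ that only adds the requirement $g_\lambda(0)=\xi$.
Both $r_\xi^-$ and $h^{r_\xi}$ are empty. So by Lemma~\ref{amalgam}(2), $r_\xi\cup j(q)$ is a condition for every $q\in\PP_\gamma$.
In particular, $r^*$ and all the $r_\xi$ always belong to $\QQ$.

In $V[G]$, let $S:=\{y\in T\mid\delta(y)\text{ is closed under }d\}$. Define $E$ by joining $y\lhd y'$ iff, for some $\eta$,
$$\sigma(y)=\eta+1,\qquad\sigma(y')=0\qquad\text{and}\qquad d(\eta,\delta(y'))=\delta(y).$$
Each $r_\xi$ forces that $y^*\in j(S)$ and $\sigma(y^*)=\xi$.

\begin{claim} $(S,E)$ is safe.
\end{claim}
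\begin{why} Let $r$ and $F$ be as in Definition~\ref{defsafe}. For $\eta<\lambda$, let $B_\eta$ be the set of all $\tau<\lambda$ that $r$ forces into $\{j(d)(\eta,\delta(x))\mid x\in F\}$.
Then $|B_\eta|<\kappa$, so that $j(B_\eta)=B_\eta$.
Every $y\in Z(r,F)$ has $\delta(y)\in B_\eta$ for some $\eta<\delta(y)$. As $\delta(y^*)=\lambda$, it is forced that $y^*\notin j(Z(r,F))$.
Now use Lemma~\ref{duality}.
\end{why}

We have thus defined a task.

\begin{claim} It is forced that for every $\eta<\lambda$, some $y\in H$ has $\sigma(y)=\eta+1$.
\end{claim}
\begin{why} Let $q\in\PP_{\gamma+1}$ and $\eta<\lambda$. Add $(j(\gamma),y^*)$ to the $h$-part of $r_{\eta+1}\cup j(q)$.
The point $y^*$ avoids $j(b^q_\gamma)$, and it lies above the points and guards of $j(q)$ at $j(\gamma)$.
It is forced to be in $j(S)$, and to have no neighbour $\lhd$-below it, since $\sigma(y^*)\neq0$.
So we have obtained a condition. By elementarity, $q$ has an extension that puts a point $y$ into $H$ and decides $\sigma(y)$ to be $\eta+1$.
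\end{why}

By Lemma~\ref{duality} and the choice of $r_0$, the set $S':=\{y\in S\mid\sigma(y)=0\}$ is forced not to be null.
So by Lemma~\ref{large}, some extension of $p$ forces that $B:=\{\delta(y')\mid y'\in H\cap S'\}$ is cofinal in $\lambda$.
Given $\eta<\lambda$, pick $y\in H$ with $\sigma(y)=\eta+1$. Let $y'\in H\cap S'$ have position above $\eta$.

$\br$ If $y'\lhd y$, then $d(\eta,\delta(y'))<\delta(y)$, because $y\in S$.

$\br$ If $y\lhd y'$, then $d(\eta,\delta(y'))\neq\delta(y)$, because $H$ is independent.

So $d(\eta,\cdot)$ omits the colour $\delta(y)$ on $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
We recursively construct an iteration of length $\lambda^+$ by choosing a task at each stage.
By Theorem~\ref{mastered}, each proper initial segment is admissible and its poset is mastered, so the recursion never breaks down.
By Lemma~\ref{basic}(3), there are only $\lambda^+$ many pairs consisting of a condition and a nice name for a graph on $\lambda$ or a colouring of $[\lambda]^2$ with $\lambda$ colours,
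and each of them belongs to some stage below $\lambda^+$.
By the usual bookkeeping, we may arrange that each pair is treated at some stage by Lemma~\ref{graphstep} or Lemma~\ref{ontostep}.

The poset $\PP_{\lambda^+}$ is ${<}\kappa$-closed and has the $\lambda^+$-cc.
Every subset of $\lambda$ that it adds appears at an intermediate stage. So by (Q4), it forces $\lambda=\kappa^+$ and $\kappa^{<\kappa}=\kappa$.
The conclusions of Lemmas \ref{graphstep} and~\ref{ontostep} persist to the final model.
By density, Clause~(2) holds there, and so does $\kappa^+\rightarrow(\kappa^+,\kappa+n)^2$ for all $n<\omega$.

Finally, given a colouring of $[\kappa^+]^2$ with colours $0,\ldots,k$, apply this relation to the colours $1,\ldots,k$ in turn.
Each time we either find a homogeneous set of order-type $\kappa+n$, or pass to a set of size $\kappa^+$ that omits the colour. This gives Clause~(1).
\end{proof}

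\begin{proof}[Proof of Theorem~\ref{thma}]
By \cite{Lav}, we may assume that $\lambda$ is supercompact and remains so after any ${<}\lambda$-directed closed forcing.
Adding a Cohen subset of $\lambda^+$ secures $2^\lambda=\lambda^+$. Now apply Theorem~\ref{thmb} with $\kappa:=\omega_1$.
\end{proof}

We have not tried to minimize the large cardinal hypothesis, and we do not know whether $\omega_2\rightarrow(\omega_2,\omega_1+\omega)^2$ is consistent.

\begin{thebibliography}{99}
\bibitem{Asp} D. Asper\'o, \emph{The consistency of a club-guessing failure at the successor of a regular cardinal}, in: Infinity, Computability, and Metamathematics, College Publications, 2014.
\bibitem{AM} D. Asper\'o and M. A. Mota, \emph{Forcing consequences of PFA together with the continuum large}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{BHT} J. E. Baumgartner, A. Hajnal and S. Todor\v{c}evi\'c, \emph{Extensions of the Erd\H{o}s--Rado theorem}, in: Finite and Infinite Combinatorics in Sets and Logic, Kluwer, 1993. arXiv:math/9311207.
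\bibitem{EHMR} P. Erd\H{o}s, A. Hajnal, A. M\'at\'e and R. Rado, \emph{Combinatorial Set Theory: Partition Relations for Cardinals}, North-Holland, 1984.
\bibitem{For} M. Foreman, \emph{Calculating quotient algebras of generic embeddings}, Israel J. Math. 193 (2013).
\bibitem{Haj} A. Hajnal, \emph{Some results and problems on set theory}, Acta Math. Acad. Sci. Hungar. 11 (1960).
\bibitem{IR1} T. Inamdar and A. Rinot, \emph{Was Ulam right? I: Basic theory and subnormal ideals}, arXiv:2107.05136.
\bibitem{IR2} T. Inamdar and A. Rinot, \emph{Was Ulam right? II: Small width and general ideals}, arXiv:2203.05615.
\bibitem{Lar} P. B. Larson, \emph{The nonstationary ideal in the $\mathbb P_{\max}$ extension}, J. Symbolic Logic 72 (2007).
\bibitem{Lav} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978).
\bibitem{LS} R. Laver and S. Shelah, \emph{The $\aleph_2$-Souslin hypothesis}, Trans. Amer. Math. Soc. 264 (1981).
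\bibitem{Mit} W. J. Mitchell, \emph{$I[\omega_2]$ can be the nonstationary ideal on $\mathrm{Cof}(\omega_1)$}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem{MT} J. T. Moore and S. Todor\v{c}evi\'c, \emph{Baumgartner's isomorphism problem for $\aleph_2$-dense suborders of $\mathbb R$}, Arch. Math. Logic 56 (2017).
\bibitem{Rad} L. B. Radin, \emph{Adding closed cofinal sequences to large cardinals}, Ann. Math. Logic 22 (1982).
\bibitem{RT} D. Raghavan and S. Todor\v{c}evi\'c, \emph{Suslin trees, the bounding number, and partition relations}, Israel J. Math. 225 (2018). arXiv:1602.07901.
\bibitem{Sie} W. Sierpi\'nski, \emph{Hypoth\`ese du continu}, Monografie Matematyczne 4, 1934.
\bibitem{Tod} S. Todor\v{c}evi\'c, \emph{Forcing positive partition relations}, Trans. Amer. Math. Soc. 280 (1983).
\end{thebibliography}
\end{document}
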